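\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{tikz}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\init}{in}
\renewcommand{\P}{\mathbb P}
\newcommand{\Oo}{\mathcal O}
\newcommand{\M}{\mathcal M}
\newcommand{\m}{\mathfrak m}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{Nef and Effective Cones of Projectivized Stable Bundles on Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

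\begin{document}

\maketitle

\begin{abstract}
We prove the analogue of the Nagata--Biran conjecture for vector bundles of every rank. For a very general stable bundle $V$ with large second Chern class on any smooth polarized surface, we show that the nef and pseudoeffective thresholds of $V$ coincide and are given by the vanishing of the top Segre class. This determines the nef and pseudoeffective cones of $\P(V)$ when the surface has Picard number one. These cones are usually irrational, even over $\P^2$, and then $\P(V)$ is not a Mori dream space.
\end{abstract}

\section{Introduction}

For a vector bundle $V$ on a smooth projective variety, effective divisors on the projective bundle $\P(V)$ correspond to sections of twists of the symmetric powers of $V$. When the base is a curve and $V$ is semistable, a theorem of Miyaoka \cite{Mi} says that the nef and pseudoeffective cones of $\P(V)$ coincide and depend only on the slope of $V$. In this paper we compute the corresponding thresholds for very general stable bundles on surfaces.

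Let $S$ be a smooth projective surface over $\C$ with an ample divisor $H$. Let $V$ be a bundle of rank $r$ with Chern classes $c_1,c_2$, and let $\xi$ be the tautological class on $\P(V)$. The problem is to decide for which real numbers $t$ the class $\xi+tH$ is nef, and for which it is pseudoeffective. There is a numerical constraint, coming from the self-intersection number
\begin{equation}\label{segre}
(\xi+tH)^{r+1}=\binom{r+1}{2}H^2\,t^2+(r+1)(c_1\cdot H)\,t+c_1^2-c_2 .
\end{equation}
When $c_2$ is large this polynomial has two real roots, and we denote the larger one by $\tau$. The class $\xi+tH$ cannot be nef for $t<\tau$.

The rank one version of the problem is classical. If $V$ is the ideal sheaf of $c_2$ very general points, then $\P(V)$ is the blowup of $S$ at these points and $\tau=\sqrt{c_2/H^2}$. The assertion that $\xi+\tau H$ is nef for large $c_2$ is the Nagata--Biran conjecture, which was recently proved by OpenAI \cite{OA1}, \cite{OA2}. In higher rank the Hilbert scheme of points is replaced by the moduli space $\M(r,L,c_2)$ of $H$-semistable sheaves of rank $r$ and determinant $L$. For large $c_2$ this space is irreducible, and its general point is a stable vector bundle. Our main result is that \eqref{segre} is again the only constraint.

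\begin{theorem}\label{main}
Fix a polarized surface $(S,H)$, a rank $r\geq 2$, and a line bundle $L$ on $S$. For every sufficiently large $c_2$, a very general bundle $V\in\M(r,L,c_2)$ satisfies
\[ \xi+tH \text{ is nef}\quad\Longleftrightarrow\quad \xi+tH\text{ is pseudoeffective}\quad\Longleftrightarrow\quad t\geq\tau \]
for all $t\in\R$. In particular, for $m\geq1$ the bundle $\Sym^mV\otimes\Oo(dH)$ is ample if $d>m\tau$, and has no nonzero sections if $d<m\tau$.
\end{theorem}

This theorem is proved in Section \ref{bundlesection}. When $S$ has Picard number one it describes both cones completely. On the plane it takes the following form.

\begin{corollary}\label{plane}
Fix $r\geq2$ and $c_1\in\Z$, and let $V$ be a very general stable bundle on $\P^2$ with these invariants and with $c_2$ sufficiently large. The nef and pseudoeffective cones of $\P(V)$ are both spanned by $H$ and $\xi+\tau H$, where
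\[ \tau=-\frac{c_1}{r}+\frac1r\sqrt{\frac{2rc_2-(r-1)c_1^2}{r+1}}. \]
For all $c_2$ outside a set of density zero, $\tau$ is irrational and $\P(V)$ is not a Mori dream space.
\end{corollary}

For example, when $r=2$ and $c_1=0$, a nonzero section of $\Sym^mV\otimes\Oo(d)$ forces $d\geq m\sqrt{c_2/3}$. This is the rank two counterpart of Nagata's inequality for plane curves.

Nakayama \cite{Na} extended Miyaoka's theorem to semistable bundles with vanishing discriminant in any dimension. For nonzero discriminant, the two thresholds have been studied for rank two bundles on Fano manifolds by Mu\~noz, Occhetta and Sol\'a Conde \cite{MOS}. The ampleness of general stable bundles, which is the case of integral $t$, has been studied by Le Potier \cite{LP} in rank two on $\P^2$, and by Huizenga and Kopper \cite{HK} on $\P^2$ and Hirzebruch surfaces. Integral twists can only locate the nef threshold between two consecutive integers.

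We deduce Theorem \ref{main} from an interpolation problem at very general points of a projective bundle. The higher-dimensional form of the Nagata--Biran conjecture, also proved by OpenAI (see \cite{It}, Theorem 1.1), does not apply to this problem. That theorem concerns an integral polarization and so many points that the Seshadri constant is at most $1/2$. We need an irrational polarization and a Seshadri constant equal to $1$, the largest value allowed by the lines in the fibers. Set
\[ q=\binom{r+1}{2},\qquad \Delta(a,b)=\conv\{(0,0),(a,0),(0,b)\}, \]
and let $\Delta_{r-1}\subseteq\R^{r-1}$ be the unit simplex. The interpolation problem reduces to the following statement about monomials.

\begin{theorem}\label{polyintro}
Let $a,b\geq(32q+4)^2$ be real numbers such that $k=qab$ is an integer. As $m\to\infty$, a nonzero polynomial with exponents in $m(\Delta(a,b)\times\Delta_{r-1})$ cannot vanish to order greater than $m+o(m)$ at each of $k$ very general points of $\C^{r+1}$.
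\end{theorem}

This is proved in Section \ref{polysection}. Throughout, we rule out effective divisors by confining the trailing exponents of sections to an explicit polytope, and we obtain sharpness by comparing volumes. This method belongs to the theory of Newton--Okounkov bodies \cite{LM}, and Cavey \cite{Ca} uses it to bound effective cones of Hilbert schemes.

When $ab$ is an integer, Theorem \ref{polyintro} follows from the degenerations that prove Nagata's conjecture \cite{OA1}, \cite{OA2}, as explained and extended by Tevelev \cite{Te}, Bruce \cite{Br} and Ito \cite{It}. We reprove what we need from this work in Sections \ref{cutsection} and \ref{nodesection}, since we must carry along the factor $\Delta_{r-1}$. The other values of $ab$ are handled in Sections \ref{rectsection} and \ref{dissection}, using semistable bundles of the coprime ranks $r$ and $r+1$ on an elliptic curve. The second new ingredient is the auxiliary bundle of Section \ref{auxsection}, which reduces an arbitrary surface and determinant to Theorem \ref{polyintro} with no loss of volume.

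\medskip

\textit{Conventions:} We work over $\C$, and the rank $r\geq2$ is fixed. For a coherent sheaf $V$ we set $\P(V)=\Proj\Sym V$. We omit pullbacks of divisor classes from the notation. \textit{Stable} means Gieseker stable with respect to $H$, and \textit{very general} means outside a countable union of proper closed subsets. A \textit{polygon} is a compact convex polygon in $\R^2$ with nonempty interior, whose vertices need not be rational.

\section{Background}

\subsection{Moduli Spaces and Positivity}

We refer to \cite{HL} for moduli of sheaves and to \cite{La} for standard facts about nef and ample classes. In addition we use the following three theorems.

\begin{theorem}[Gieseker--Li \cite{GL}, O'Grady \cite{OG}; see \cite{HL}, Chapter 9]\label{irred}
Fix $(S,H)$, $r$ and $L$. For all sufficiently large $c_2$, the moduli space $\M(r,L,c_2)$ is irreducible, and its general point is a slope stable vector bundle.
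\end{theorem}

\begin{theorem}[Sommese; see \cite{La}, Theorem 7.1.1]\label{connected}
On a smooth projective variety $Y$, the zero locus of a section of an ample vector bundle of rank less than $\dim Y$ is connected.
\end{theorem}

For a line bundle $D$ on a projective variety of dimension $n$, set
\[ \widehat h^i(D)=\limsup_{m\to\infty}\frac{h^i(mD)}{m^n/n!}. \]
These functions are homogeneous, and extend continuously to real divisor classes.

\begin{theorem}[de Fernex--K\"uronya--Lazarsfeld \cite{FKL}]\label{fkl}
Let $D$ be a line bundle on a projective variety. Suppose that there is a very ample divisor $D'$ such that $\widehat h^i(D-\epsilon D')=0$ for all $i>0$ and all sufficiently small $\epsilon\geq0$. Then $D$ is ample.
\end{theorem}

\subsection{Multiplicities and Trailing Terms}

Let $A$ be a nonzero finite-dimensional space of holomorphic functions, or of sections of a line bundle, on a connected complex manifold $\Omega$.

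\begin{definition}
For $k\geq1$, let $\mult_k(A)$ be the largest integer $j$ such that, for every choice of distinct points $p_1,\dots,p_k\in\Omega$, some nonzero element of $A$ vanishes to order at least $j$ at each $p_i$.
\end{definition}

Thus $\mult_k(A)<j$ if and only if the jet map
\[ A\to\bigoplus_{i=1}^k\Oo_{p_i}/\m_{p_i}^j \]
is injective for some choice of points. In that case it is injective outside a proper analytic subset of $\Omega^k$, which is Zariski closed if the data are algebraic. It follows that $\mult_k(A)$ is unchanged by restricting to a connected open subset of $\Omega$, or by multiplying $A$ by a nonzero function. It can only decrease on passing to a subspace.

Injectivity is an open condition on matrices, so we have the following.

\begin{lemma}\label{limit}
Suppose that a sequence of spaces $A^{(\nu)}$ of functions on $\Omega$ have bases converging locally uniformly to a basis of $A$. Then $\mult_k(A^{(\nu)})\leq\mult_k(A)$ for all large $\nu$. \qed
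\end{lemma}

Now let $(u,v)=(u,v_2,\dots,v_n)$ be local coordinates on $\Omega$. The \textit{trailing term} along $u=0$ of a nonzero function $f=\sum_ju^jf_j(v)$ is its first nonzero summand. Let $\init(A)$ be the span of the trailing terms of elements of $A$. The next lemma is standard (compare \cite{It}, Proposition 3.4).

\begin{lemma}\label{trailing}
We have $\mult_k(A)\leq\mult_k(\init(A))$.
\end{lemma}

\begin{proof}
Choose a basis of $A$ adapted to the filtration by order of vanishing along $u=0$. Its trailing terms form a basis of $\init(A)$. If $f$ has trailing term $u^jf_j(v)$, then $\epsilon^{-j}f(\epsilon u,v)\to u^jf_j(v)$ as $\epsilon\to0$. Rescaling $u$ does not change $\mult_k$, so Lemma \ref{limit} applies.
\end{proof}

Our bounds on $\mult_k$ ultimately come from nef divisors. On a blowup at finitely many points, $E$ always denotes the sum of the exceptional divisors.

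\begin{lemma}\label{nefbound}
Let $\Lambda$ be a real divisor class on a projective variety of dimension $n\geq 2$, with $\Lambda^n=k$. Suppose that $\Lambda-E$ is nef on the blowup at some $k$ smooth points. If $D$ is an effective Cartier divisor such that $m\Lambda-D$ is nef, then $\mult_k(H^0(\Oo(D)))\leq m$.
\end{lemma}

\begin{proof}
If $D-jE$ is effective on this blowup, then
\[ 0\leq(D-jE)\cdot(\Lambda-E)^{n-1}\leq(m\Lambda-jE)\cdot(\Lambda-E)^{n-1}=k(m-j).\qedhere \]
\end{proof}

\section{The Product of a Polygon and a Simplex}\label{polysection}

The goal of this section is to prove Theorem \ref{polyintro}. We first treat triangles of integral normalized area, then certain rectangles of fractional area, and finally cut a large triangle into pieces that reduce to these two cases.

Let $Z_m$ be the space of polynomials of degree at most $m$ in $z_1,\dots,z_{r-1}$. For a bounded set $\Sigma\subseteq\R^2$, let $\langle\Sigma\rangle$ be the span of the monomials $x^iy^j$ with $(i,j)\in\Sigma\cap\Z^2$. For a polygon $P$, we write $|P|$ for its \textit{normalized area}, which is twice its Euclidean area. The polytope $P\times\Delta_{r-1}$ has volume $q|P|/(r+1)!$.

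\begin{definition}
For a polygon $P$, set
\[ \mult_k(P)=\limsup_{m\to\infty}\frac1m\mult_k(\langle mP\rangle\otimes Z_m). \]
We say that $P$ is \textit{tight} if $k=q|P|$ is an integer and $\mult_k(P)\leq1$.
\end{definition}

Theorem \ref{polyintro} asserts that $\Delta(a,b)$ is tight. Bounded errors do not affect this definition. Indeed, suppose that sets $\Sigma_m\subseteq\Z^2$ lie within a fixed distance of translates of $mP$. Then there is an integer $c$, independent of $m$, such that a lattice translate of $\Sigma_m$ lies in $mP+cP=(m+c)P$. Therefore
\begin{equation}\label{error}
\limsup_{m\to\infty}\frac1m\mult_k(\langle\Sigma_m\rangle\otimes Z_m)\leq\mult_k(P).
\end{equation}
In particular $\mult_k(P)$ is invariant under real translations, as well as under $GL_2(\Z)$. None of our degenerations involves the variables $z_i$, so we always have $\init(A\otimes Z_m)=\init(A)\otimes Z_m$.

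\subsection{Cutting and Compressing}\label{cutsection}

\begin{lemma}\label{lattice}
Every lattice polygon is tight.
\end{lemma}

\begin{proof}
The polytope $P\times\Delta_{r-1}$ defines a toric variety with a very ample divisor $\Lambda$ of degree $k=q|P|$, and $H^0(\Oo(m\Lambda))=\langle mP\rangle\otimes Z_m$. By Bertini's theorem, $r+1$ general members of $|\Lambda|$ meet transversely in $k$ points of the torus. On the blowup at these points $\Lambda-E$ is base point free, so Lemma \ref{nefbound} applies.
\end{proof}

The next lemma is a form of Dumnicki's cutting method \cite{Du}.

\begin{lemma}\label{cut}
If a line cuts $P$ into two tight polygons, then $P$ is tight.
\end{lemma}

\begin{proof}
Call the pieces $P'$ and $P''$, and set $k'=q|P'|$ and $k''=q|P''|$. Fix a large $m$. By translating the cutting line of $mP$ slightly, we find an affine function $\lambda(i,j)=\lambda_0+\lambda_1i+\lambda_2j$ that is nonzero on $mP\cap\Z^2$, such that the lattice points with $\lambda<0$ lie in $mP'$ and those with $\lambda>0$ lie in $mP''$. This splits $\langle mP\rangle\otimes Z_m$ as $A'\oplus A''$. It suffices to show that
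\[ \mult_{k'+k''}(A'\oplus A'')\leq\max\{\mult_{k'}(A'),\mult_{k''}(A'')\}. \]

Let $l$ exceed the right side. Choose $k'$ points of $(\C^*)^2\times\C^{r-1}$ at which the jet map of $A'$ modulo $\m^l$ is injective, and $k''$ such points for $A''$. For real $\epsilon>0$, move the first group by $(x,y)\mapsto(\epsilon^{\lambda_1}x,\epsilon^{\lambda_2}y)$, and the second group by the inverse map. For small $\epsilon$ the two groups are disjoint.

Consider the jet matrix at all $k'+k''$ points, with columns indexed by monomials. Up to rescaling rows, the motion multiplies the column of $x^iy^jz^\alpha$ by $\epsilon^{\lambda(i,j)}$ in the rows of the first group, and by $\epsilon^{-\lambda(i,j)}$ in the rows of the second. Multiply this column by $\epsilon^{|\lambda(i,j)|}$. As $\epsilon\to0$ the matrix tends to a block diagonal matrix whose two blocks are injective. It is therefore injective for small $\epsilon$.
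\end{proof}

We say that $P$ has \textit{type} $(a,b)$ if $|P|=ab$ and, after applying an element of $GL_2(\Z)$, the polygon $P$ has height $b$ and contains a horizontal segment of length $a$. There are two basic examples.
\begin{itemize}
\item A triangle on which some primitive integral linear function has range of length $b$ has type $(|P|/b,b)$.
\item A quadrilateral with a diagonal equal to $a$ times a primitive integral vector has type $(a,|P|/a)$.
\end{itemize}
The following compression argument is used in the proof of the Nagata--Biran conjecture (see \cite{It}, Section 4).

\begin{lemma}\label{compress}
If $P$ has type $(a,b)$, then $\mult_k(P)\leq\mult_k(\Delta(a,b))$ for all $k$.
\end{lemma}

\begin{proof}
First let $P$ be any polygon. Let $\ell(y)$ be the length of its horizontal slice at height $y$, and let $P^*=\{(x,y)\mid 0\leq x\leq\ell(y)\}$, where $y$ ranges over the heights of $P$. The monomials in the $j$th row of $mP$ span a space with basis
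\[ y^jx^{i_0}(x-1)^i,\qquad i=0,\dots,n, \]
for some $i_0$ and some $n\leq m\ell(j/m)$. Their trailing terms along $u=x-1=0$ are the monomials $u^iy^j$, whose exponents lie in $mP^*$. Lemma \ref{trailing} gives $\mult_k(P)\leq\mult_k(P^*)$.

If $P$ has type $(a,b)$, then in suitable coordinates $\ell$ is a nonnegative concave function on an interval of length $b$, with maximum at least $a$ and integral $ab/2$. This forces $P^*$ to be a triangle with a side of length $b$ on the vertical axis and its third vertex on the line $x=a$. The same operation in the vertical direction turns $P^*$ into $\Delta(a,b)$.
\end{proof}

\subsection{Trailing Terms Near a Node}\label{nodesection}

Polygons with irrational slopes arise by letting a curve acquire a node. The next proposition is an elementary version of the degeneration of theta functions in \cite{OA1}, \cite{Te}, and of the tropical bound in \cite{Br}.

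Let $x_1,x_2$ be coordinates near the origin of $\C^2$, and fix $0<\theta<1$. For a holomorphic germ $G$ and small real $s>0$, set
\[ G^s(x)=G(s^\theta x,s^{1-\theta}x^{-1}),\qquad \tfrac12<|x|<2. \]
This is the restriction of $G$ to an annulus in the curve $x_1x_2=s$.

\begin{proposition}\label{node}
Let $J$ be a finite set of nonnegative integers. For each $j\in J$, let $d_j\geq0$ be a real number and $B_j$ a finite-dimensional space of germs such that
\[ \ord G(x_1,0)+\ord G(0,x_2)\leq d_j\qquad\text{for all nonzero }G\in B_j. \]
Set
\[ A^s=\bigoplus_{j\in J}y^jB_j^s,\qquad \Sigma=\{(i,j)\in\Z\times J\mid -\theta d_j\leq i\leq(1-\theta)d_j\}. \]
For fixed $k$ and $m$, we have $\mult_k(A^s\otimes Z_m)\leq\mult_k(\langle\Sigma\rangle\otimes Z_m)$ for all sufficiently small $s$.
\end{proposition}

\begin{proof}
Fix $j$ and a norm on $B_j$. Expand $G\in B_j$ as
\[ G=\sum_{i\geq0}g_i(x_1x_2)\,x_1^i+\sum_{i<0}g_i(x_1x_2)\,x_2^{-i}. \]
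Then
\[ G^s=\sum_{i\in\Z}g_i(s)\,s^{\omega(i)}x^i,\qquad\text{where }\omega(i)=\max\{\theta i,(\theta-1)i\}. \]
Let $\omega_0=\theta(1-\theta)d_j$, and let $I$ be the set of integers with $\omega(i)\leq\omega_0$. This is the $j$th row of $\Sigma$. Write $G^s=G^s_I+G^s_{\mathrm{rest}}$, where the first summand collects the terms with $i\in I$.

If $g_i(0)=0$ for all $i\in I$, then $\ord G(x_1,0)>(1-\theta)d_j$ and $\ord G(0,x_2)>\theta d_j$, so $G=0$. The map $G\mapsto(g_i(s))_{i\in I}$ is therefore injective at $s=0$. Hence there is a $c>0$ such that
\[ \|G^s_I\|\geq c\,s^{\omega_0}\|G\| \]
for all $G\in B_j$ and all small $s$, where the left side is the Hermitian norm of the vector of coefficients. On the other hand, Cauchy's estimates give a constant $K$ with $|g_i(s)|\leq K^{|i|+1}\|G\|$ for small $s$. Since $\omega(i)>\omega_0$ for $i\notin I$, and $\omega$ grows linearly, we get
\[ \sup_{1/2<|x|<2}|G^s_{\mathrm{rest}}|=o(s^{\omega_0})\,\|G\|=o(1)\,\|G^s_I\|, \]
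uniformly in $G$.

Choose a basis of $B_j^s$ whose $I$-parts are orthonormal. Any sequence $s\to0$ has a subsequence along which these $I$-parts converge, for all $j\in J$ simultaneously. The bases themselves then converge uniformly to the same limits. We obtain bases of $A^s$ converging to a basis of a subspace of $\langle\Sigma\rangle$, and Lemma \ref{limit} gives the inequality far along the subsequence. Since the original sequence was arbitrary, it holds for all small $s$.
\end{proof}

As a first application we change the shape of a triangle. For simplices in place of products, this is Proposition 8.1 of \cite{It}.

\begin{proposition}\label{stretch}
If $0<c\leq\min\{a/3,b/2\}$, then for all $k$ we have
\[ \mult_k(\Delta(a,b))\leq\mult_k(\Delta(ab/c,c)). \]
\end{proposition}

\begin{proof}
Give $x$ and $y$ the weights $1/a$ and $1/b$, and let $R_d$ be the space of polynomials of weighted degree at most $d$. Then $R_m=\langle m\Delta(a,b)\rangle$. The polynomial $F=y^2-x^2-x^3$ has weighted degree $\delta=\max\{3/a,2/b\}$. The curve $F=0$ has a node at the origin, so we can choose local coordinates there with $F=x_1x_2$. This curve is parametrized by $x=v^2-1$, $y=v^3-v$, and the branches of the node correspond to $v=\pm1$. An element of $R_d$ pulls back to a polynomial in $v$ of degree at most $d\kappa$, where
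\[ \kappa=\max\{2a,3b\}=ab\delta. \]

Fix $m$. For $0\leq j\leq m/\delta$, let $B_j$ be a complement to $F\cdot R_{m-(j+1)\delta}$ in $R_{m-j\delta}$. No nonzero element of $B_j$ is divisible by $F$, so $B_j$ satisfies the hypothesis of Proposition \ref{node} with $d_j=(m-j\delta)\kappa$. For small $s$, the space $B_j$ is also a complement to $(F-s)R_{m-(j+1)\delta}$.

Any nonzero element of $R_m$ can be written as $(F-s)^jG$, where $G\in R_{m-j\delta}$ is not divisible by the irreducible polynomial $F-s$. Its trailing term along $u=F-s=0$ therefore lies in $u^jB_j^s$. Lemma \ref{trailing} and Proposition \ref{node} now give $\mult_k(\Delta(a,b))\leq\mult_k(T)$, where
\[ T=\conv\{(-\theta\kappa,0),\ ((1-\theta)\kappa,0),\ (0,1/\delta)\} \]
and $\theta\in(0,1)$ is arbitrary. Note that $|T|=ab$.

We have $\kappa\delta=ab\delta^2\geq6$, so $\kappa>1/\delta$. We can therefore choose $\theta\in(0,1)$ and $n\in\Z$ with
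\[ \theta\kappa+n/\delta=ab/c. \]
The hypothesis on $c$ says that $ab/c\geq\kappa$, so $n/\delta\geq(1-\theta)\kappa$. The range of the function $x+ny$ on $T$ is then $[-\theta\kappa,n/\delta]$, which has length $ab/c$. Thus $T$ has type $(c,ab/c)$, and Lemma \ref{compress} completes the proof.
\end{proof}

\begin{corollary}\label{integral}
A polygon of type $(a,b)$ with $a,b\geq3$ and $ab\in\Z$ is tight.
\end{corollary}

\begin{proof}
Lemma \ref{compress} and Proposition \ref{stretch} reduce this to the lattice triangle $\Delta(ab,1)$, which is tight by Lemma \ref{lattice}.
\end{proof}

\subsection{Rectangles of Height Two}\label{rectsection}

So far we have only produced tight polygons for which the number of points is divisible by $q$. The remaining residues come from the fact that an elliptic curve carries semistable bundles of every rank and degree \cite{At}.

\begin{proposition}\label{rect}
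If $w\geq7$ and $2w\in\frac1{r(r+1)}\Z$, then the rectangle $P=[0,w]\times[0,2]$ is tight.
\end{proposition}

\begin{proof}
Since $r$ and $r+1$ are coprime, we can write $w=w_1+w_2$ with $2w_1\in\frac1r\Z$, $2w_2\in\frac1{r+1}\Z$, and $w_1,w_2\geq3$. By Lemma \ref{cut}, it suffices to treat the case
\[ w\geq3,\qquad 2w\in\tfrac1\rho\Z,\qquad\rho\in\{r,r+1\}. \]
Set $k=q|P|=4qw$, which is an integer, and $b=2w-4\geq2$.

We first degenerate to an elliptic ruled surface. We have
\[ \langle mP\rangle=H^0(\P^1\times\P^1,\Oo(\lfloor mw\rfloor,2m)). \]
Let $C\subseteq\P^1\times\P^1$ be a smooth curve of bidegree $(2,2)$, with local equation $u$. In local trivializations, the trailing terms of $\langle mP\rangle$ along $C$ lie in
\begin{equation}\label{ruled}
\bigoplus_{j=0}^mu^jH^0(C,\Oo_C(\lfloor mw\rfloor-2j,2m-2j)).
\end{equation}
Let $R=\P(\Oo_C\oplus\Oo_C(2,2))$, with tautological class $\zeta$ and fiber class $f$. Then $\zeta$ is base point free and $\zeta^2=8$. The space \eqref{ruled} is the space of sections of $\Oo_R(m)\otimes\Oo_C(\lfloor mw\rfloor-2m,0)$, which has numerical class $m\zeta+b_mf$ with $b_m\leq mb$.

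On $Y=R\times\P^{r-1}$, let $\eta$ be the sum of $\zeta$ and the hyperplane class, and set $\Lambda=\eta+bf$. This class is ample, and
\[ \Lambda^{r+1}=q(\zeta+bf)^2=q(8+2b)=k. \]
By Lemmas \ref{trailing} and \ref{nefbound}, it suffices to find $k$ points of $Y$ for which $\Lambda-E$ is nef.

Let $U$ be a semistable bundle on $C$ of rank $\rho$ and slope $-b$. Since $b>1$, the dual $U^*$ is globally generated, and so is the bundle $U^*\otimes\Oo(\eta)$ on $Y$. The latter is also ample, since it is the twist by $\Lambda$ of the nef $\mathbb Q$-twisted bundle $U^*\langle-bf\rangle$. The zero locus $\Gamma$ of a general section is smooth of codimension $\rho$, with class
\[ c_\rho(U^*\otimes\Oo(\eta))=\eta^\rho+\rho b\,f\eta^{\rho-1}=\Lambda^\rho. \]
If $\rho=r+1$, then $\Gamma$ consists of $k$ distinct points $p_1,\dots,p_k$. If $\rho=r$, then $\Gamma$ is an irreducible curve by Theorem \ref{connected}, and we let $p_1,\dots,p_k$ be any distinct points on it. In that case $\Lambda\cdot\Gamma=k$, so $\Lambda-E$ has degree zero on the strict transform of $\Gamma$.

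Let $B\subseteq Y$ be an integral curve not contained in $\Gamma$, with multiplicity $m_i$ at $p_i$. The section defines a map $U\to\Oo(\eta)$ that vanishes at every $p_i$ and is nonzero on $B$. On the normalization of $B$, its image is a line bundle of degree at most $\eta\cdot B-\sum m_i$. The pullback of $U$ to this curve is semistable of slope $-b(f\cdot B)$, so
\[ \eta\cdot B-\sum m_i\geq-b(f\cdot B). \]
This says that $\Lambda-E$ has nonnegative degree on the strict transform of $B$. It has positive degree on curves in the exceptional divisors, so it is nef.
\end{proof}

\subsection{Large Triangles}\label{dissection}

The following result contains Theorem \ref{polyintro}.

\begin{theorem}\label{poly}
A polygon of type $(a,b)$ with $a,b\geq(32q+4)^2$ and $qab\in\Z$ is tight.
\end{theorem}

\begin{proof}
Set $n=16q+1$, so that $2n+2=32q+4$. By Lemma \ref{compress} and Proposition \ref{stretch}, it suffices to treat the triangle $\Delta(a_1,2n+2)$, where
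\[ a_1=\frac{ab}{2n+2}\geq(2n+2)^3. \]
Choose the integer $j$ with $q\leq j<2q$ and $j\equiv qab\pmod q$, and set
\[ w=\frac{nj}{4q},\qquad a_0=\frac{(n+1)w}{2}. \]
Then $7\leq w<n$, and so $a_1-a_0\geq3$. Moreover $4w=16j+j/q$, so $ab-4w$ is an integer.

Cut the triangle along the line joining $(0,2n+2)$ to $(a_0,0)$, which passes through $(w,2n-2)$. Cut the left piece along $x=w$, and cut the new left piece along $y=2$. The four resulting polygons are shown below, not to scale.

\[ \begin{tikzpicture}[scale=0.8]
\draw[thick] (0,0)--(10,0)--(0,4)--cycle;
\draw (0,4)--(5,0);
\draw (2,0)--(2,2.4);
\draw (0,0.9)--(2,0.9);
\node at (5.2,0.9) {$P_1$};
\node at (2.9,0.7) {$P_2$};
\node at (1,1.9) {$P_3$};
\node at (1,0.45) {$P_4$};
\node[below] at (2,0) {$w$};
\node[below] at (5,0) {$a_0$};
\node[below] at (10,0) {$a_1$};
\node[left] at (0,0.9) {$2$};
\node[left] at (0,4) {$2n+2$};
\end{tikzpicture} \]

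The rectangle $P_4$ has $|P_4|=4w$, and it is tight by Proposition \ref{rect} because $2w=nj/(r(r+1))$. We check that Corollary \ref{integral} applies to the other pieces.

The triangle $P_2$ has type $(2nj,32q)$. The trapezoid $P_3$ has $|P_3|=64qw=16nj$, and one of its diagonals is the vector
\[ (-w,2n)=\frac{n}{4q}(-j,8q). \]
This is $\lambda$ times a primitive vector, where $\lambda=\frac n{4q}\gcd(j,8q)$ satisfies $4\leq\lambda\leq w$. So $P_3$ has type $(\lambda,64qw/\lambda)$, and both entries are at least $3$. Finally, $P_1$ has type $(a_1-a_0,2n+2)$, and
\[ |P_1|=(ab-4w)-|P_2|-|P_3|\in\Z. \]
All four pieces are tight, and three applications of Lemma \ref{cut} finish the proof.
\end{proof}

\section{Stable Bundles on Surfaces}\label{bundlesection}

We now prove Theorem \ref{main}. We construct a bundle $W$ on $S$ such that the trailing terms of sections on $\P(W)$ are confined to the product of a trapezoid and a simplex. Theorem \ref{poly} then produces a nef class on a blowup of $\P(W)$. This blowup maps onto the projectivization of a stable torsion-free sheaf, which we deform to a very general bundle.

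\subsection{An Auxiliary Bundle}\label{auxsection}

Fix a multiple $d$ of $r$ so large that $dH$ is very ample and $|dH|$ contains an integral curve $\{F_0=0\}$ with an ordinary node $p$. Such a curve exists by Bertini's theorem on the blowup of $S$ at $p$. Let $\{F_1=0\}$ be a smooth member of $|dH|$ avoiding $p$, and consider the pencil $C_s=\{F_0=sF_1\}$. Let $g$ be the genus of its smooth members, and set
\[ N=\Oo(dH),\qquad e=d^2H^2\geq2. \]
Fix $j_0\geq 1$ such that $H^1(S,N^{j-1})=0$ and $je>2g-2$ for all $j\geq j_0$. For a smooth member $C_s$ and integers $j_0\leq j_1\leq j_2$, we regard
\[ A(C_s;j_1,j_2)=\bigoplus_{j=j_1}^{j_2}H^0(C_s,N^j) \]
as a space of functions on the total space of $N^{-1}|_{C_s}$.

\begin{lemma}\label{curve}
There is a smooth member $C$ of the pencil such that
\[ \mult_k(A(C;j_1,j_2)\otimes Z_m)\leq\mult_k(\langle\Sigma\rangle\otimes Z_m) \]
for all $k,m,j_1,j_2$ and all $\theta\in(0,1)$, where
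\[ \Sigma=\{(i,j)\in\Z^2\mid j_1\leq j\leq j_2,\ -\theta ej\leq i\leq(1-\theta)ej\}. \]
\end{lemma}

\begin{proof}
The spaces $A(C_s;j_1,j_2)$ form a vector bundle over the set of $s$ for which $C_s$ is smooth, and injectivity of a jet map is a Zariski open condition on $s$ and the points. So for each $(k,m,j_1,j_2)$, the number $\mult_k(A(C_s;j_1,j_2)\otimes Z_m)$ takes its minimum value at all but finitely many $s$. Choose $C$ outside these countably many exceptions. It then suffices to prove each inequality for one smooth $C_s$, which may depend on all of the data.

Choose coordinates at $p$ with $F_0/F_1=x_1x_2$, and trivialize $N$ near $p$ by $F_1$. Let $B_j$ be a complement to $F_0\cdot H^0(S,N^{j-1})$ in $H^0(S,N^j)$. A nonzero element of $B_j$ meets the integral curve $\{F_0=0\}$ properly, with intersection number $ej$. So $B_j$ satisfies the hypothesis of Proposition \ref{node} with $d_j=ej$. For small $s$, the space $B_j$ is also a complement to $(F_0-sF_1)H^0(S,N^{j-1})$, and so it restricts isomorphically onto $H^0(C_s,N^j)$. The space $A^s$ of Proposition \ref{node} is therefore the restriction of $A(C_s;j_1,j_2)$ to an open set, and the inequality follows.
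\end{proof}

We fix this curve $C$. Since $r$ divides $L\cdot C$, there is a line bundle $M$ on $C$ with $M^r\simeq L|_C$. Theorem \ref{main} is unaffected by tensoring all sheaves with $\Oo(nH)$, which replaces $L$ by $L(rnH)$ and $M$ by $M(nH)$. We may therefore assume that $M$ is globally generated of positive degree, and that $L(-C)$ is globally generated with $H^1(S,L(-C))=0$.

\begin{lemma}\label{aux}
There is a vector bundle $W$ on $S$ with $W|_C\simeq M^{\oplus r}$ and an exact sequence
\[ 0\to L^{-1}\to\Oo_S^{\oplus(r+1)}\to W\to0. \]
\end{lemma}

\begin{proof}
A globally generated bundle of rank $r$ on a curve is generated by $r+1$ general sections. This gives a surjection $\Oo_C^{\oplus(r+1)}\to M^{\oplus r}$, whose kernel is $M^{-r}\simeq L^{-1}|_C$. The inclusion of the kernel is given by $r+1$ sections of $L|_C$ with no common zero. These lift to $S$, and the lifts can be modified by sections of $L(-C)$, which generate $L$ away from $C$. Since $r+1>\dim S$, general lifts have no common zero. Take $W$ to be the cokernel of the map they define.
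\end{proof}

Let $Y=\P(W)$. We have $\det W=L$ and $c_2(W)=L^2$. The class $\xi$ on $Y$ is base point free, and $\xi+hC$ is ample for $h>0$. Setting $y_0=\deg(M)/e$, formula \eqref{segre} becomes
\begin{equation}\label{volW}
(\xi+hC)^{r+1}=qeh(2y_0+h).
\end{equation}

\begin{proposition}\label{boundW}
Let $k$ be a sufficiently large integer, and define $h>0$ by $(\xi+hC)^{r+1}=k$. Then
\begin{equation}\label{hyp}
\limsup_{m\to\infty}\frac1m\mult_k\big(H^0(Y,\Oo(m\xi+\lfloor mh\rfloor C))\big)\leq1.
\end{equation}
\end{proposition}

\begin{proof}
Write $l=\lfloor mh\rfloor$. The class $m\xi-C$ is not effective, because $\xi$ is nef and $(m\xi-C)\cdot\xi^r=-L\cdot C<0$. A nonzero section of $\Sym^mW\otimes N^l$ therefore vanishes to order at most $l$ along $C$.

Choose a local equation $u$ for $C$, and a local frame of $W$ compatible with the isomorphism $W|_C\simeq M^{\oplus r}$. The trailing terms along $C$ of our sections lie in
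\[ \bigoplus_{j=0}^lu^{l-j}H^0(C,M^m\otimes N^j)\otimes Z_m. \]
Let $j_1$ be the least integer with $j_1e\geq m\deg M+g$. Then $N^{j_1}\otimes M^{-m}$ has a nonzero section on $C$. Multiplying by this section and by a power of $u$, and using $u^{-1}$ as the fiber coordinate, embeds the space above in $A(C;j_1,j_1+l)\otimes Z_m$.

We have $j_1=my_0+O(1)$, and in particular $j_1\geq j_0$ for large $m$. By Lemma \ref{trailing}, Lemma \ref{curve} and \eqref{error}, the left side of \eqref{hyp} is at most $\mult_k(T)$, where $T$ is the trapezoid
\[ T=\{(x,y)\mid y_0\leq y\leq y_0+h,\ -\theta ey\leq x\leq(1-\theta)ey\} \]
and $\theta\in(0,1)$ is arbitrary. By \eqref{volW} we have $q|T|=k$. One diagonal of $T$ is the vector
\[ h\left(\frac{e(y_0+h)}{h}-\theta e,\ 1\right). \]
Since $e\geq2$, we can choose $\theta$ so that the first entry in parentheses is an integer. Then $T$ has type $(h,e(2y_0+h))$. As $h\to\infty$ with $k$, Theorem \ref{poly} shows that $T$ is tight for all large $k$.
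\end{proof}

\subsection{From Multiplicities to Nefness}

The bound \eqref{hyp} says that certain jet maps are injective. Their sources and targets have asymptotically equal dimensions, so they are also nearly surjective. The next proposition uses only that $W$ is globally generated and that $C$ is very ample.

\begin{proposition}\label{nef}
Suppose that $h>0$, that $(\xi+hC)^{r+1}=k$, and that \eqref{hyp} holds. Then $\xi+hC-E$ is nef on the blowup $\widetilde Y$ of $Y$ at $k$ very general points.
\end{proposition}

\begin{proof}
Let $A_m=H^0(Y,\Oo(m\xi+\lfloor mh\rfloor C))$. The classes $\xi$ and $C$ are effective, so asymptotic Riemann--Roch for the ample classes $\xi+h'C$, with $0<h'<h$ rational, gives
\[ \dim A_m\geq\frac{km^{r+1}}{(r+1)!}-o(m^{r+1}). \]
By \eqref{hyp} there are integers $\nu_m\geq m$, with $\nu_m=m+o(m)$, such that at very general points $p_1,\dots,p_k$ all of the maps
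\[ A_m\to\bigoplus_i\Oo_{p_i}/\m_{p_i}^{\nu_m} \]
are injective. The target has dimension $km^{r+1}/(r+1)!+o(m^{r+1})$, so the cokernel has dimension $o(m^{r+1})$.

Now take rational numbers $h'>h$ and $0<c<1$, and let $m$ be sufficiently divisible. Multiplying $A_m$ by a power of a section of $\Oo(C)$ that is nonzero at the points, we see that the cokernel of
\[ H^0(Y,\Oo(m\xi+mh'C))\to\bigoplus_i\Oo_{p_i}/\m_{p_i}^{mc} \]
also has dimension $o(m^{r+1})$. Set $D=\xi+h'C-cE$. By Serre vanishing on $Y$, for large $m$ this cokernel is $H^1(\widetilde Y,\Oo(mD))$, and the cohomology of $\Oo(mD)$ vanishes in degrees at least two. Thus $\widehat h^i(D)=0$ for all $i>0$.

The positive rational multiples of these classes $D$ are the rational points of an open cone in the span of $\xi$, $C$ and $E$. This span contains a very ample class, so Theorem \ref{fkl} shows that every such $D$ is ample. Their limit $\xi+hC-E$ is nef.
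\end{proof}

\subsection{The Nef and Effective Cones of $\P(V)$}\label{conesection}

A point $p_i\in Y$ consists of a point $s_i\in S$ and a surjection $\lambda_i:W\to\C_{s_i}$, up to scale. For general $p_1,\dots,p_k$ the $s_i$ are distinct, and we define a torsion-free sheaf $V_0$ by
\[ 0\to V_0\to W\xrightarrow{(\lambda_i)}\bigoplus_{i=1}^k\C_{s_i}\to0. \]
It has rank $r$, determinant $L$, and $c_2(V_0)=c_2(W)+k$.

\begin{lemma}\label{stable}
For sufficiently large $k$ and general points, $V_0$ is stable.
\end{lemma}

\begin{proof}
A saturated subsheaf of $W$ restricts to a subsheaf of the semistable bundle $W|_C$, and $C\in|dH|$. So $W$ is slope semistable. Consider the saturated subsheaves $F\subseteq W$ with $0<\rk F<r$ that have the same slope as $W$. Any destabilizing subsheaf of $V_0$ is contained in $F\cap V_0$ for such an $F$ of the same rank, so it suffices to test the subsheaves $F\cap V_0$.

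By Grothendieck's lemma (\cite{HL}, Lemma 1.7.9), these $F$ are parametrized by a scheme of finite type, of dimension at most $c$, say. In particular $\chi(F)$ is bounded. For each $F$, the points of $Y$ whose surjection vanishes on $F$ form a proper closed subset. A dimension count then shows that for general $p_1,\dots,p_k$, no $F$ is killed by more than $c$ of the $\lambda_i$. Therefore
\[ \frac{\chi(F\cap V_0)}{\rk F}\leq\frac{\chi(F)-k+c}{\rk F}<\frac{\chi(W)-k}{r}=\frac{\chi(V_0)}{r} \]
for all $F$ once $k$ is large, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $c_2=c_2(W)+k$, with $k$ large enough for Theorem \ref{irred}, Proposition \ref{boundW} and Lemma \ref{stable} to apply. Let $h$ be as in Proposition \ref{boundW}. The polynomial \eqref{segre} for $c_2$ is the corresponding polynomial for $W$ minus $k$, so its larger root is $\tau=dh$. Choose very general points $p_1,\dots,p_k\in Y$. By Proposition \ref{nef}, the class $\xi+\tau H-E$ is nef on $\widetilde Y$.

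Near $s_i$, choose local parameters $x,y$ and a frame $e_1,\dots,e_r$ of $W$ such that $V_0$ is generated by $xe_1,ye_1,e_2,\dots,e_r$. This description has two consequences. First, $\P(V_0)$ is locally the hypersurface $xT_1=yT_0$ in $S\times\P^r$, so it is irreducible. Second, the image of the composite $V_0\to W\to\Oo_Y(1)$ on $Y$ is the twist of $\Oo_Y(1)$ by the ideal of $\{p_1,\dots,p_k\}$. We obtain a birational morphism $\widetilde Y\to\P(V_0)$ under which the tautological class pulls back to $\xi-E$. This morphism is surjective, so $\xi+\tau H$ is nef on $\P(V_0)$. Since $\xi+tH$ is ample on $\P(V_0)$ for large $t$, it is ample for every $t>\tau$.

The stable locus of $\M(r,L,c_2)$ is a geometric quotient of a subscheme of a Quot scheme, which carries a universal sheaf. Ampleness is an open condition on the fibers of a proper morphism (\cite{La}, Theorem 1.2.17). So for each rational $t>\tau$, the stable sheaves $V$ for which $\xi+tH$ is ample on $\P(V)$ form an open subset of $\M(r,L,c_2)$. This subset contains $V_0$, so it is dense by Theorem \ref{irred}. A very general bundle $V$ lies in all of these subsets, and then $\xi+\tau H$ is nef on $\P(V)$.

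By the definition of $\tau$ we have $(\xi+\tau H)^{r+1}=0$, so this nef class is not big. If $\xi+tH$ were pseudoeffective for some $t<\tau$, then $\xi+\tau H$ would be a positive combination of a pseudoeffective class and an ample class, and hence big. This proves the two equivalences. The last assertion follows, since the sections of $\Sym^mV\otimes\Oo(dH)$ are those of $\Oo(m\xi+dH)$, and this bundle is ample exactly when $m\xi+dH$ is (\cite{La}, Section 6.2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{plane}]
The classes $\xi$ and $H$ span $N^1(\P(V))_\R$, and $H$ is nef but not big. Theorem \ref{main} therefore gives both cones, and solving \eqref{segre} gives the formula for $\tau$. The radicand is a nonconstant linear function of $c_2$ with bounded denominator, so it is a rational square only on a set of density zero. The nef cone of a Mori dream space is rational polyhedral.
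\end{proof}

\subsection{Examples}

We have not tried to optimize the lower bound on $c_2$, which depends on $S$, $H$, $r$ and $L$. Some bound is necessary, just as Nagata's inequality fails for small numbers of points.

\begin{example}
A stable rank two bundle on $\P^2$ with $c_1=0$ and $c_2=2$ has jumping lines, on which it has a quotient of negative degree. So $\xi+tH$ is not nef for $t<1$, while $\tau=\sqrt{2/3}$.
\end{example}

When the relevant area is an integer, the proof gives much smaller bounds.

\begin{example}
Take $S=\P^2$, $r=2$, $c_1=0$ and $c_2=3j$ with $j\geq9$. Here we can use $W=\Oo^{\oplus2}$, with $C$ a line, $k=3j$ and $h=\sqrt j$. Condition \eqref{hyp} says that $\Delta(h,h)$ is tight, which holds by Corollary \ref{integral}. The saturated rank one subsheaves of $W$ of slope zero are the constant line subbundles. Each is killed by at most one $\lambda_i$, so $V_0$ is stable because $k-1>k/2$. The moduli spaces of semistable sheaves on $\P^2$ are irreducible \cite{DL}, so the argument of Section \ref{conesection} applies.

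For instance, if $V$ is very general with $c_2=30$, then $\P(V)$ is a smooth rational threefold of Picard number two whose nef and pseudoeffective cones are both spanned by $H$ and $\xi+\sqrt{10}\,H$.
\end{example}

When $S$ has larger Picard number, Theorem \ref{main} computes the slice of the two cones by the plane spanned by $\xi$ and $H$. Our bound on $c_2$ is not uniform in $H$, so we do not obtain the entire cones in that case.

\end{document}
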